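\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak{A}}
\newcommand{\fb}{\mathfrak{B}}
\newcommand{\fg}{\mathfrak{G}}
\newcommand{\fh}{\mathfrak{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eq}{\mathrm{eq}}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\gd}{gd}
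\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}

\title{Finitely Homogeneous Structures Interpret No Pseudoplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A pseudoplane is an incidence structure in which every point lies on infinitely many lines and every line has infinitely many points, while two points share only finitely many lines and two lines only finitely many points. Lachlan conjectured that no pseudoplane is $\omega$-categorical, and Hrushovski refuted this. We prove that no pseudoplane is interpretable in a homogeneous structure with a finite relational signature, or in the model-complete core of a reduct of such a structure. This settles a problem which goes back to Macpherson and which Thomas solved for binary signatures. It also answers a question of Evans, Hubi\v{c}ka, and Ne\v{s}et\v{r}il about sparse graphs. We then determine the stable formulas of an arbitrary finitely homogeneous structure: they are the Boolean combinations of formulas which say that two tuples have a common algebraic imaginary of a given kind.
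\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A \emph{pseudoplane} consists of a non-empty set of points, a set of lines, and an incidence relation such that
\begin{itemize}
\item every point lies on infinitely many lines, and every line has infinitely many points;
\item two distinct points lie on finitely many common lines, and two distinct lines have finitely many common points.
\end{itemize}
Examples are the projective plane over an infinite field and the tree in which every vertex has infinite degree. Neither is $\omega$-categorical. Lachlan~\cite{Lac74} conjectured in 1974 that there is no $\omega$-categorical pseudoplane, and he showed that a stable $\omega$-categorical structure which interprets no pseudoplane is $\omega$-stable. The conjecture played a central role in the development of geometric stability theory. It holds for $\omega$-stable structures~\cite{CHL85}, but Hrushovski~\cite{Hru88} constructed a stable counterexample.

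Many $\omega$-categorical structures that occur in Ramsey theory, in constraint satisfaction, and in computation with atoms have a stronger finiteness property. A structure is \emph{finitely homogeneous} if it has a finite relational signature and every isomorphism between finite substructures extends to an automorphism. Examples are $(\Q;<)$, the Rado graph, and the generic partial order. Few structures are known that are $\omega$-categorical and yet, for a reason other than their number of types, cannot be interpreted in any finitely homogeneous structure. The main result of this kind is the theorem of Macpherson~\cite{Mac91} that a finitely homogeneous structure interprets no infinite group. The corresponding problem for pseudoplanes has remained open.

\begin{question}[see~\cite{Mac91,Tho98}]\label{q:main}
Can a finitely homogeneous structure interpret a pseudoplane?
\end{question}

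Thomas~\cite{Tho98} showed that the answer is no if all relations are at most binary. In higher arity, related results are known under model-theoretic assumptions. In particular, Baldwin, Freitag, and Mutchnik~\cite{BFM24} proved that simple finitely homogeneous structures have finite rank and are one-based.

A variant of the question arises in Ramsey theory. Evans, Hubi\v{c}ka, and Ne\v{s}et\v{r}il~\cite{EHN19} proved that a structure which interprets a sparse graph with all degrees infinite has no $\omega$-categorical Ramsey expansion. They asked whether a finitely homogeneous structure can interpret such a graph~\cite[Section~7]{EHN19}. Finitely homogeneous structures have since turned out to be wilder than expected: they need not have a precompact Ramsey expansion~\cite{BHK26}, and they can have continuum many reducts~\cite{CFKP26}.

Our starting point is the work of Bodirsky, Bodor, and Marimon~\cite{BBM25} on model-complete cores. They show that a structure need not interpret its model-complete core, although it always trace defines it in the sense of Walsberg~\cite{Wal26}. They also study \emph{Lachlan's class}, which consists of the $\omega$-stable first-order reducts of finitely homogeneous structures, and prove that its members are trace definable in $(\N;=)$. This suggests looking for obstructions to interpretability that survive taking cores. It also suggests asking whether stability reduces to equality in \emph{every} finitely homogeneous structure, one formula at a time.

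\subsection*{Contributions}
We answer Question~\ref{q:main} in the negative, with no assumption on the arity or on the theory. More generally, \emph{if a non-empty graph is interpretable in a finitely homogeneous structure and has no subgraph $K_{t,t}$ for some $t$, then it has a vertex of finite degree} (Theorem~\ref{thm:main}). This also answers the question of Evans, Hubi\v{c}ka, and Ne\v{s}et\v{r}il. The only property that we use is that some finite colouring of the $k$-tuples determines all types. This property is preserved by interpretations and by taking model-complete cores, so the theorem holds for all structures that can be reached by these two operations.

Our second result describes the stable formulas of all these structures (Theorem~\ref{thm:stable}). \emph{A formula $\varphi(\bar x;\bar y)$ is stable if and only if it is a Boolean combination of conditions $F(\bar x)\cap G(\bar y)\neq\emptyset$, where $F$ and $G$ are definable maps whose values are finite sets of imaginaries.} In particular, every stable formula is, as a bipartite relation, the trace of a relation definable in $(\N;=)$. The ambient structure may have the independence property and the strict order property. We also obtain that the stable structures to which our results apply are exactly those in Lachlan's class (Corollary~\ref{cor:lachlan}).

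The classical arguments about pseudoplanes use a rank or an independence relation, and neither is available here. We work instead with the \emph{grid dimension} of a structure. This is the largest $r$ for which there is an infinite $r$-dimensional array of elements whose entries are algebraic over data attached to their $r$ coordinates. In Section~\ref{sec:grids} we show that it is finite. The proof uses the Graham--Rothschild theorem; the idea of playing a Ramsey theorem against bounded arity is Macpherson's~\cite{Mac91}, and his theorem on groups is a special case of ours. In Section~\ref{sec:sequences} we organise the indiscernible sequences of a structure into a new structure of the same kind. This rests on the fact that they have only finitely many types, which is also exploited in~\cite{BFM24}. In Section~\ref{sec:pseudoplanes} we find, among the indiscernible sequences of a supposed counterexample, a counterexample of smaller grid dimension.

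\section{Preliminaries}

We write $[n]$ for $\{1,\dots,n\}$ and refer to~\cite{Hod93,TZ12} for basic model theory. Apart from monster models, structures are countable and have a countable relational signature. The domain of $\fa$ is denoted by $A$. Interpretations may use finitely many parameters.

We use the following properties of $\omega$-categorical structures without comment. A relation is definable over a finite set $P$ if and only if it is preserved by the automorphisms that fix $P$ pointwise. The size of the algebraic closure $\acl(X)$ of a finite set $X$ is bounded in terms of $|X|$. The same holds in each sort of $\fa^{\eq}$. Until Subsection~\ref{sub:graphs}, algebraic closure does not include imaginaries.

Graphs are undirected and have no loops. A graph is \emph{$K_{t,t}$-free} if no $t$ distinct vertices have $t$ common neighbours. Similarly, a relation $R\subseteq X\times Y$ is $K_{t,t}$-free if it contains no product of two sets of size $t$. A graph is \emph{sparse} if for some $\kappa$ every subgraph with $n$ vertices has at most $\kappa n$ edges.

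\begin{definition}
A \emph{generalised pseudoplane} is a non-empty graph which is $K_{t,t}$-free for some $t$ and in which every vertex has infinite degree.
\end{definition}

\begin{remark}\label{rem:generalised}
The incidence graph of an $\omega$-categorical pseudoplane is a generalised pseudoplane, because the number of common points of two lines is bounded. This uses only one of the two finiteness conditions, so it also applies to the so-called weak pseudoplanes. A non-empty sparse graph with all degrees infinite is a generalised pseudoplane as well, since it is $K_{t,t}$-free for $t>2\kappa$.
\end{remark}

\subsection{Finitely coded structures}

Let $\chi\colon A^k\to C$ be a map. The \emph{$\chi$-diagram} of $(a_1,\dots,a_n)\in A^n$ is the map $[n]^k\to C$ given by $(i_1,\dots,i_k)\mapsto\chi(a_{i_1},\dots,a_{i_k})$.

\begin{definition}
A \emph{code} for $\fa$ is a map $\chi\colon A^k\to C$, with $k\geq 2$ and $C$ finite, such that any two finite tuples with the same $\chi$-diagram have the same type in $\fa$. We call $\fa$ \emph{finitely coded} if it has a code.
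\end{definition}

A code need not be definable. A structure with a code $\chi\colon A^k\to C$ has at most $|C|^{n^k}$ types of $n$-tuples, and hence is $\omega$-categorical.

Recall that the \emph{model-complete core} of an $\omega$-categorical structure $\fa$ is the $\omega$-categorical structure which is homomorphically equivalent to $\fa$ and in which every formula is equivalent to an existential positive one.

\begin{lemma}\label{lem:closure}
Every finitely homogeneous structure is finitely coded. The class of finitely coded structures is closed under interpretations and under taking model-complete cores.
\end{lemma}

\begin{proof}
In a finitely homogeneous structure, choose $k\geq 2$ at least as large as all arities and let $\chi(\bar a)$ be the quantifier-free type of $\bar a$.

Now let $\chi\colon A^k\to C$ be a code for $\fa$. Suppose that $\fb$ is interpreted in $\fa$ with parameters $\bar c$, and choose for each $b\in B$ a tuple $\rho(b)$ that represents it. Colour $(b_1,\dots,b_k)$ by the $\chi$-diagram of $\rho(b_1)\cdots\rho(b_k)\bar c$. The diagram of $(b_1,\dots,b_n)$ under this colouring determines the $\chi$-diagram of $\rho(b_1)\cdots\rho(b_n)\bar c$, and therefore the type of $(b_1,\dots,b_n)$ in $\fb$.

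For the model-complete core $\fb$ of $\fa$ we follow~\cite[Section~3.6]{BBM25}. Let $h\colon\fb\to\fa$ and $g\colon\fa\to\fb$ be homomorphisms. Since $g\circ h$ is elementary, an existential positive formula holds of $\bar b$ in $\fb$ if and only if it holds of $h(\bar b)$ in $\fa$. So the type of $h(\bar b)$ determines that of $\bar b$, and $\bar b\mapsto\chi(h(\bar b))$ is a code for $\fb$.
\end{proof}

\begin{notation}
Given $\fa$ and a code $\chi$, we fix an elementary extension $(\fa^\star,\chi)$ of $(\fa,\chi)$ such that both it and $\fa^\star$ are sufficiently saturated and strongly homogeneous. For each $n$, the defining property of a code is first-order, so it also holds in $\fa^\star$. Unless we mention $\chi$, all formulas, types, automorphisms, and algebraic closures refer to the signature of $\fa$.
\end{notation}

The following is Neumann's separation lemma~\cite{Neu76}, combined with compactness.

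\begin{fact}\label{fact:neumann}
Let $X,Y,Z\subseteq A^\star$ be countable, with $Y\cap\acl(X)=\emptyset$. Then some automorphism $\alpha$ of $\fa^\star$ fixes $\acl(X)$ pointwise and satisfies $\alpha(Y)\cap Z=\emptyset$.
\end{fact}

\subsection{Ramsey theory}

The \emph{pattern} of $(q_1,\dots,q_n)\in\Q^n$ is the total preorder $\{(i,j): q_i\leq q_j\}$ on $[n]$. The pattern of a tuple of points of $\Q^r$ is the list of its patterns in the $r$ coordinates. We need three standard results. The first follows by repeated application of the product Ramsey theorem.

\begin{fact}[see~\cite{GRS90}]\label{fact:product}
Colour the $k$-tuples of points of $\N^r$ with finitely many colours. For every $m$ there are sets $I_1,\dots,I_r\subseteq\N$ of size $m$ such that the colour of a $k$-tuple from $I_1\times\dots\times I_r$ depends only on its pattern.
\end{fact}

\begin{fact}[Graham and Rothschild~\cite{GR71}]\label{fact:GR}
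For all $s,c\geq 1$ there is an $r$ with the following property. For every colouring, with $c$ colours, of the partitions of $[r]$ into $s$ blocks, there is a partition of $[r]$ into $s+1$ blocks all of whose coarsenings with $s$ blocks have the same colour.
\end{fact}

\begin{fact}[{see~\cite[Sections~5.1 and~7.1]{TZ12}}]\label{fact:extract}
Let $(\bar a_j)_{j\in\Q}$ be a sequence of tuples of the same countable length in $\fa^\star$, and let $\bar c$ be a finite tuple. Then there is a sequence $(\bar b_j)_{j\in\Q}$, indiscernible over $\bar c$ in $(\fa^\star,\chi)$, such that every formula over $\bar c$ which holds of all increasing tuples from $(\bar a_j)$ holds of all increasing tuples from $(\bar b_j)$.
\end{fact}

We say that $(\bar b_j)$ is \emph{extracted} from $(\bar a_j)$. If some of the coordinates of $(\bar a_j)$ already form an indiscernible sequence, then extraction does not change the type of that sequence.

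\section{Grids}\label{sec:grids}

In this section we introduce the invariant on which the main proof descends, and we show that it is finite.

\begin{definition}
Let $\fa$ be $\omega$-categorical and $r\geq 1$. An \emph{$r$-grid} in $\fa$ consists of pairwise distinct elements $a(i_1,\dots,i_r)\in A$, for $(i_1,\dots,i_r)\in\N^r$, and sets $E_{l,i}\subseteq A$ of bounded finite size, for $l\in[r]$ and $i\in\N$, such that
\[
a(i_1,\dots,i_r)\in\acl(E_{1,i_1}\cup\dots\cup E_{r,i_r})\qquad\text{for all }i_1,\dots,i_r.
\]
The \emph{grid dimension} $\gd(\fa)$ is the supremum of all $r$ such that $\fa$ has an $r$-grid.
\end{definition}

Every infinite structure has a $1$-grid, and an $(r+1)$-grid yields an $r$-grid by fixing a coordinate. A grid in an elementary extension of $\fa$ lies in a countable elementary substructure, which is isomorphic to $\fa$. So we may look for grids in $\fa^\star$.

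\begin{example}\label{ex:group}
An infinite $\omega$-categorical group has infinite grid dimension. Indeed, it is locally finite, so it has an infinite abelian subgroup~\cite{HK64}. In this subgroup we can choose elements $e_{l,i}$ one at a time so that the sums $e_{1,i_1}+\dots+e_{r,i_r}$ are pairwise distinct, since each step excludes only finitely many values.
\end{example}

We call a set $P$ \emph{independent} if $p\notin\acl(P\setminus\{p\})$ for all $p\in P$. A large independent set inside the algebraic closure of a small set forces many types.

\begin{lemma}\label{lem:count}
Let $\fa$ be finitely coded, let $E\subseteq A^\star$ be finite, and let $P\subseteq\acl(E)$ be non-empty and independent. Suppose that every element of $P$ has at most $\beta$ conjugates over $E$. Then the number of types of $2|E|$-tuples is at least
\[
\frac{1}{4\beta}\exp\Big(\frac{|P|}{32\beta^2}\Big).
\]
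\end{lemma}

\begin{proof}
Let $\bar e$ enumerate $E$, and let $O_p\subseteq\acl(E)$ be the set of conjugates of $p$ over $E$. For $X\subseteq P$ define a vector $n(X)\in\{0,\dots,\beta\}^P$ by
\[
n(X)_p:=|O_p\cap\acl(X)|.
\]
By Fact~\ref{fact:neumann} there is an automorphism $\alpha$ with $\acl(\alpha\bar e)\cap\acl(\bar e)=\acl(X)$. Then $n(X)_p=|O_p\cap\acl(\alpha\bar e)|$. Automorphisms that fix $\bar e$ preserve each $O_p$, so the type of $(\bar e,\alpha\bar e)$ determines $n(X)$. It therefore suffices to bound from below the number $N$ of distinct vectors $n(X)$.

Choose $X\subseteq P$ uniformly at random. Put $\varepsilon_p:=1$ if $p\in X$ and $\varepsilon_p:=-1$ otherwise, and let $\Sigma:=\sum_{p}\varepsilon_p\,n(X)_p$. Independence gives $n(X\cup\{p\})_p\geq n(X\setminus\{p\})_p+1$, so $\Sigma$ has expectation at least $|P|/2$. Since $\Sigma\leq\beta|P|$, we have $\Sigma\geq|P|/4$ with probability at least $1/(4\beta)$.

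On the other hand, fix $n\in\{0,\dots,\beta\}^P$. By Hoeffding's inequality~\cite{Hoe63}, the probability that $\sum_p\varepsilon_pn_p\geq|P|/4$ is at most $\exp(-|P|/(32\beta^2))$. The union bound gives $N\exp(-|P|/(32\beta^2))\geq 1/(4\beta)$.
\end{proof}

\begin{theorem}\label{thm:grid}
Every finitely coded structure has finite grid dimension.
\end{theorem}

\begin{proof}
Let $\chi\colon A^k\to C$ be a code for $\fa$, and let $\Pi$ be the set of total preorders on $[k]$. Put $K:=k^2$, and let $D_1,\dots,D_s$ be the subsets of $[K]$ of size $k-1$. Let $r$ be given by Fact~\ref{fact:GR} for $s$ and $c:=|C|^{|\Pi|^s}$. We show that $\fa$ has no $r$-grid.

Suppose that it has one, with $|E_{l,i}|\leq d$ for all $l,i$. Let $\beta$ bound the size of the algebraic closure of $rd$ elements. By Fact~\ref{fact:product} and compactness, there is such a grid in $\fa^\star$, indexed by $\Q^r$ instead of $\N^r$, in which the $\chi$-value of $k$ entries depends only on the pattern of their indices. Let $f\colon\Pi^r\to C$ describe this dependence. As $\chi$ is a code, the type of any finite tuple of entries also depends only on the pattern of the indices.

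\emph{Step 1: merging coordinates.} We number the blocks of a partition of $[r]$ in the order of their least elements, and identify the partition with the map $w$ that sends each element to the number of its block. Colour a partition $w$ with $s$ blocks by the function
\[
\Pi^s\to C,\qquad(\pi_1,\dots,\pi_s)\mapsto f(\pi_{w(1)},\dots,\pi_{w(r)}).
\]
Let $u\colon[r]\to[s+1]$ be a partition as in Fact~\ref{fact:GR}, and put
\begin{align*}
b(i_1,\dots,i_{s+1})&:=a(i_{u(1)},\dots,i_{u(r)}),\\
g(\pi_1,\dots,\pi_{s+1})&:=f(\pi_{u(1)},\dots,\pi_{u(r)}).
\end{align*}
The entries of $b$ are pairwise distinct, and $g$ describes their $\chi$-values. Merging the last block of $u$ into block $l$ does not change the numbering of the first $s$ blocks. Hence
\begin{equation}\label{eq:insensitive}
g(\pi_1,\dots,\pi_s,\pi_l)=g(\pi_1,\dots,\pi_s,\pi_1)\qquad\text{for all }l\in[s]\text{ and }\pi_1,\dots,\pi_s\in\Pi.
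\end{equation}

\emph{Step 2: two families of the same type.} Let $m\geq 2$. For a word $v\in[m]^K$, let $\lambda(v)\in[m^K]$ be its position in the lexicographic order. Let $\lambda_l(v)\in[m^{k-1}]$ be the position of its restriction to $D_l$ in the lexicographic order of $[m]^{D_l}$. Define
\begin{align*}
p_v&:=b(\lambda_1(v),\dots,\lambda_s(v),\lambda_1(v)),\\
q_v&:=b(\lambda_1(v),\dots,\lambda_s(v),\lambda(v)).
\end{align*}
Consider $k$ words $v_1,\dots,v_k$. At most $k-1$ positions occur as the first difference of two of them, because each such position is also the first difference of two that are consecutive in the lexicographic order. Choose $l$ such that $D_l$ contains all these positions. Then $(\lambda(v_1),\dots,\lambda(v_k))$ and $(\lambda_l(v_1),\dots,\lambda_l(v_k))$ have the same pattern. By~\eqref{eq:insensitive},
\[
\chi(q_{v_1},\dots,q_{v_k})=\chi(p_{v_1},\dots,p_{v_k}).
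\]
So the tuples $(p_v)_{v\in[m]^K}$ and $(q_v)_{v\in[m]^K}$ have the same type.

\emph{Step 3: counting.} Since $\lambda$ is injective, the $q_v$ are distinct. They also form an independent set. Indeed, replacing the last index $\lambda(v)$ of a single $q_v$ by $\lambda(v)+\varepsilon$, for a rational $0<\varepsilon<1$, changes this element but does not change the pattern of the family. By Step~2, the set $P$ of all $p_v$ is therefore independent and has size $m^K$.

Let $E$ be the union of the sets $E_{l,i}$ for $l\in[r]$ and $i\in[m^{k-1}]$. Then $|E|\leq rd\,m^{k-1}$. Every $p_v$ is algebraic over at most $rd$ elements of $E$, so it has at most $\beta$ conjugates over $E$. Lemma~\ref{lem:count} gives
\[
\frac{1}{4\beta}\exp\Big(\frac{m^{k^2}}{32\beta^2}\Big)\leq|C|^{(2rd)^k\,m^{k(k-1)}}.
\]
The numbers $r$, $d$, and $\beta$ do not depend on $m$, so this fails for large $m$.
\end{proof}

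Together with Lemma~\ref{lem:closure} and Example~\ref{ex:group}, this recovers Macpherson's theorem on groups.

\section{The structure of indiscernible sequences}\label{sec:sequences}

Throughout this section, $\fa$ is an infinite structure with a code $\chi\colon A^k\to C$. By a \emph{sequence} we mean a map $Z\colon\Q\to A^\star$; its values are its \emph{entries}. A tuple $\bar Z=(Z_1,\dots,Z_n)$ of sequences is \emph{coherent} if the sequence of tuples $\bar Z(j):=(Z_1(j),\dots,Z_n(j))$, for $j\in\Q$, is indiscernible. The \emph{type} of $\bar Z$ is the type of the infinite tuple of its entries. A set of sequences is coherent if all finite tuples from it are.

\begin{proposition}\label{prop:derived}
There is a countable coherent set $A'$ of sequences with the following properties.
\begin{enumerate}
\item Let $\bar Z$ be a possibly empty tuple from $A'$, and let $(\bar Z_0,\bar Y_0)$ be a coherent tuple such that $\bar Z_0$ has the same type as $\bar Z$. Then there is a tuple $\bar Y$ from $A'$ such that $(\bar Z,\bar Y)$ has the same type as $(\bar Z_0,\bar Y_0)$.
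\item Let $\fa'$ be the structure on $A'$ which has one relation for each type of finite coherent tuples. Then $\fa'$ is homogeneous and finitely coded.
\end{enumerate}
\end{proposition}

\begin{proof}
By Fact~\ref{fact:extract}, each type of coherent $n$-tuples is realised by a tuple $\bar Z$ which is coherent even in $(\fa^\star,\chi)$. For such a tuple, the $\chi$-diagram of $\bar Z(1)\cdots\bar Z(k)$ determines the $\chi$-value of any $k$ entries, and hence the type of $\bar Z$. So for each $n$ there are only finitely many types of coherent $n$-tuples.

View the finite coherent sets as structures with one relation for each type. The resulting class is closed under substructures and has countably many isomorphism types. It also has the amalgamation property, including over the empty set. Indeed, let $(\bar Z_1,\bar Y_1)$ and $(\bar Z_2,\bar Y_2)$ be coherent, where $\bar Z_1$ and $\bar Z_2$ have the same type. After applying an automorphism of $\fa^\star$ we have $\bar Z_1=\bar Z_2$, and any tuple extracted from $(\bar Z_1,\bar Y_1,\bar Y_2)$ is an amalgam.

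Let $\fa'$ be the Fra\"iss\'e limit of this class. By compactness we may take its domain to be a coherent set of sequences, and by a further extraction we may assume that this set is coherent in $(\fa^\star,\chi)$. Item~(1) is the extension property of the Fra\"iss\'e limit. For~(2), colour each $k$-tuple $\bar Z$ from $A'$ by the $\chi$-diagram of $\bar Z(1)\cdots\bar Z(k)$. As above, the diagram of a tuple from $A'$ under this colouring determines the type of its entries. By homogeneity, it determines its type in $\fa'$.
\end{proof}

\begin{remark}\label{rem:distinct}
By coherence, distinct $Z,Y\in A'$ satisfy $Z(j)\neq Y(j)$ for all $j$. Moreover, if $Z,Y\in A'$ and $Z(j)=Y(j')$ with $j\neq j'$, then the equality persists when we move $j$ slightly, so $Z$ is constant. Hence the elements $Z(j)$, for non-constant $Z\in A'$ and $j\in\Q$, are pairwise distinct.
\end{remark}

\subsection{Algebraic closure}

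We write $\acl'$ for algebraic closure in $\fa'$. For $F\subseteq\Q$, let $\bar Y(F)$ be the set of entries of $\bar Y$ with index in $F$.

\begin{lemma}\label{lem:acl}
For every $n$ there are a finite set $F\subseteq\Q$ and an infinite set $J\subseteq\Q$ with the following property. If $\bar Y\in(A')^n$ and $Z\in\acl'(\bar Y)$, then $Z(j)\in\acl(\bar Y(F\cup\{j\}))$ for all $j\in J$.
\end{lemma}

\begin{proof}
Let $Z\in\acl'(\bar Y)$. We first show that $Z(0)\in\acl(\bar Y(\Q))$. Suppose not. Translations of $\Q$ induce elementary maps on the entries of $(Z,\bar Y)$, so no entry of $Z$ is algebraic over $\bar Y(\Q)$. Let $m\in\N$. By Fact~\ref{fact:neumann} there are sequences $Z_1,\dots,Z_m$, with pairwise disjoint sets of entries, such that each $(Z_i,\bar Y)$ has the type of $(Z,\bar Y)$. Extraction from $(Z_1,\dots,Z_m,\bar Y)$ preserves these types and the inequalities $Z_i(j)\neq Z_{i'}(j)$ for $i\neq i'$. By Proposition~\ref{prop:derived}, the element $Z$ has at least $m$ conjugates over $\bar Y$ in $\fa'$. Since $m$ was arbitrary, this is a contradiction.

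So $Z(0)\in\acl(\bar Y(F\cup\{0\}))$ for some finite $F\subseteq\Q\setminus\{0\}$. There are finitely many possible types of $(Z,\bar Y)$, so one set $F$ works for all of them. Let $J$ be an open interval that contains $0$ and is disjoint from $F$. The claim follows from coherence.
\end{proof}

\subsection{Closed sets}

\begin{definition}
For a formula $\varphi(x;\bar u)$ in the signature of $\fa$, let
\[
[\varphi]:=\{Z\in A' : \text{there is $\bar c$ in $A^\star$ such that $\fa^\star\models\varphi(Z(j);\bar c)$ for all $j\in\Q$}\}.
\]
We call the sets of this form \emph{closed}.
\end{definition}

Whether $Z$ belongs to $[\varphi]$ depends only on the type of $Z$. So closed sets are invariant under $\Aut(\fa')$, and there are only finitely many of them. The set $A'$ is closed. So is the intersection of two closed sets, as we see by taking the conjunction of two formulas with disjoint parameter variables. Hence every $Z\in A'$ lies in a smallest closed set, which we denote by $\cl(Z)$.

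\begin{definition}
A sequence $Z\in A'$ is \emph{minimal} if it is non-constant and $\cl(Y)=\cl(Z)$ for every non-constant $Y\in\cl(Z)$.
\end{definition}

\begin{lemma}\label{lem:projection}
Let $\theta(x,\bar y;\bar u)$ be a formula in the signature of $\fa$. Let $S$ be the set of all $Z\in A'$ for which there are $\bar Y$ in $A'$ and $\bar c$ in $A^\star$ such that $\theta(Z(j),\bar Y(j);\bar c)$ holds for all $j$. Then $S$ is closed.
\end{lemma}

\begin{proof}
Clearly $S\subseteq[\exists\bar y\,\theta]$. Conversely, let $\bar c$ witness that $Z\in[\exists\bar y\,\theta]$. For every $j$ choose $\bar b_j$ with $\theta(Z(j),\bar b_j;\bar c)$, and extract from $(Z(j),\bar b_j)_{j\in\Q}$ over $\bar c$. We obtain a coherent tuple $(Z_0,\bar Y_0)$ such that $Z_0$ has the type of $Z$ and $\theta(Z_0(j),\bar Y_0(j);\bar c)$ holds for all $j$. Proposition~\ref{prop:derived}(1) gives $\bar Y$ in $A'$ such that $(Z,\bar Y)$ has the type of $(Z_0,\bar Y_0)$. Then $\bar Y$ and a conjugate of $\bar c$ witness that $Z\in S$.
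\end{proof}

\section{Non-interpretability of pseudoplanes}\label{sec:pseudoplanes}

In the next two subsections we assume that $\fg$ is a finitely coded generalised pseudoplane, and we fix $t$ such that $\fg$ is $K_{t,t}$-free. Let $\fg'$ be the structure from Proposition~\ref{prop:derived}.

We call $Z,Y\in G'$ \emph{neighbours} if $Z(j)$ and $Y(j)$ are adjacent for all $j$. This defines a graph on $G'$ which is invariant under $\Aut(\fg')$. By Remark~\ref{rem:distinct}, it is $K_{t,t}$-free. Moreover, fewer than $t$ vertices of $\fg^\star$ are adjacent to all entries of a given non-constant sequence in $G'$. In particular,
\begin{equation}\label{eq:constant}
\text{a non-constant element of $G'$ has only finitely many constant neighbours.}
\end{equation}

For a closed set $U$, let $N_n(U)$ be the set of elements of $G'$ with at least $n$ neighbours in $U$. Adjacency and distinctness in $G'$ can be tested entry by entry, so $N_n(U)$ is closed by Lemma~\ref{lem:projection}. As there are only finitely many closed sets, $N_\infty(U):=\bigcap_nN_n(U)$ is closed as well. The proof of Lemma~\ref{lem:projection} also shows that $N_n(G')=[\delta_n]$, where $\delta_n(x)$ says that $x$ has at least $n$ neighbours. Hence $N_\infty(G')=G'$.

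\subsection{Finding an edge with minimal endpoints}

\begin{definition}
A \emph{free edge} is a pair $(Z,Y)$ of non-constant neighbours such that $Y\notin\acl'(Z)$ and $Z\notin\acl'(Y)$.
\end{definition}

\begin{lemma}\label{lem:free}
Let $S,T\subseteq G'$ be sets of non-constant sequences, not both empty. Suppose that every element of $S$ has infinitely many neighbours in $T$, and vice versa. Then $S\times T$ contains a free edge.
\end{lemma}

\begin{proof}
Since $\fg'$ is $\omega$-categorical, we can choose $Z\in S\cup T$ such that $|\acl'(Z)|$ is as large as possible. By symmetry we may assume that $Z\in S$. Let $Y\in T$ be a neighbour of $Z$ outside the finite set $\acl'(Z)$. If $Z\in\acl'(Y)$, then $\acl'(Z)\subsetneq\acl'(Y)$, contrary to the choice of $Z$. So $(Z,Y)$ is free.
\end{proof}

The next lemma is the central step of the proof.

\begin{lemma}\label{lem:minimal}
There is a free edge $(Z,Y)$ such that both $Z$ and $Y$ are minimal.
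\end{lemma}

\begin{proof}
By~\eqref{eq:constant} and $N_\infty(G')=G'$, Lemma~\ref{lem:free} applies when both sets consist of all non-constant elements of $G'$. So free edges exist. Choose a free edge $(Z,Y)$ for which the pair $(S,T):=(\cl(Z),\cl(Y))$ is minimal with respect to componentwise inclusion. The infinitely many conjugates of $Y$ over $Z$ show that $Z\in N_\infty(T)$. Since this set is closed, and by symmetry, we have
\[
S\subseteq N_\infty(T)\qquad\text{and}\qquad T\subseteq N_\infty(S).
\]
Let $S^\circ$ be the set of non-constant $X\in S$ with $\cl(X)\neq S$, and define $T^\circ$ in the same way. We have to show that $S^\circ$ and $T^\circ$ are empty.

\medskip
\noindent\textbf{Claim.} Every element of $T^\circ$ has infinitely many neighbours in $S^\circ$.
\medskip

Let $Y_0\in T^\circ$ and $U:=\cl(Y_0)$. Then $U\subsetneq T$, and so $Y\notin U$.

We first show that $Z$ has only finitely many neighbours in $U$. Otherwise $S\subseteq N_\infty(U)$, and we also have $U\subseteq T\subseteq N_\infty(S)$. By~\eqref{eq:constant}, Lemma~\ref{lem:free} then applies to the non-constant elements of $S$ and $U$. It yields a free edge in $S\times U$, which contradicts the choice of $(Z,Y)$.

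Let $s\geq 0$ be the number of neighbours of $Z$ in $U$, including the constant ones. For $n\in\N$, let $W_n$ be the set of all $X\in G'$ such that
\[
\text{$X$ has $n$ distinct neighbours in $S$, each with at least $s$ neighbours in $U\setminus\{X\}$.}
\]
This condition asserts the existence of finitely many elements of $G'$ which lie in given closed sets and satisfy given adjacencies and inequalities. So $W_n$ is closed by Lemma~\ref{lem:projection}. Each of the infinitely many conjugates of $Z$ over $Y$ has $s$ neighbours in $U$, and $Y\notin U$. Hence $Y\in W_n$. It follows that $T\subseteq W_n$, and in particular $Y_0\in W_n$.

Unlike $Y$, the sequence $Y_0$ belongs to $U$. So each of the $n$ neighbours that witness $Y_0\in W_n$ has at least $s+1$ neighbours in $U$. As $n$ was arbitrary, $Y_0$ has infinitely many neighbours in $S\cap N_{s+1}(U)$. This set is closed and does not contain $Z$, so its non-constant elements belong to $S^\circ$. The claim now follows from~\eqref{eq:constant}.

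\medskip
By symmetry, every element of $S^\circ$ has infinitely many neighbours in $T^\circ$. If one of the two sets were non-empty, Lemma~\ref{lem:free} would give a free edge in $S^\circ\times T^\circ$. This again contradicts the choice of $(Z,Y)$.
\end{proof}

Minimal sequences are useful because their entries are determined, up to finitely many choices, by the entries of a neighbour.

\begin{lemma}\label{lem:rigid}
Let $Z\in G'$ be minimal and let $Y$ be a non-constant neighbour of $Z$. Then there is a finite set $P\subseteq G^\star$ such that $Z(j)\in\acl(P\cup\{Y(j)\})$ for all $j\in\Q$.
\end{lemma}

\begin{proof}
Write $\cl(Z)=[\varphi]$, and let $\bar c$ be such that $\varphi(Z(j);\bar c)$ holds for all $j$. Let $b_1,\dots,b_n$, where $0\leq n<t$, be the vertices of $\fg^\star$ that are adjacent to all entries of $Z$. If some entry of $Y$ were among them, then by coherence all entries of $Y$ would be, which is impossible.

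Fix $j\in\Q$. Let $X$ be the set of vertices of $\fg^\star$ that satisfy $\varphi(x;\bar c)$ and are adjacent to the $n+1$ distinct vertices $b_1,\dots,b_n,Y(j)$. Then $Z(j)\in X$. It suffices to show that $X$ is finite, since we can then let $P$ consist of $\bar c$ and $b_1,\dots,b_n$.

Suppose that $X$ is infinite. Then it contains the entries of a non-constant indiscernible sequence, and some $Z_0\in G'$ has the same type as this sequence. Let $V$ be the closed set of all sequences in $G'$ whose entries have at least $n+1$ common neighbours. Then $Z_0\in[\varphi]\cap V$. Since $Z$ is minimal, we get $Z\in\cl(Z_0)\subseteq V$. This contradicts the definition of $n$.
\end{proof}

\subsection{Lowering the grid dimension}

\begin{proposition}\label{prop:descent}
There is a finitely coded generalised pseudoplane $\fh$ such that $\gd(\fg)\geq\gd(\fh)+1$.
\end{proposition}

\begin{proof}
Let $(Z,Y)$ be as in Lemma~\ref{lem:minimal}. Consider the graph on $G'$ whose edges are the images of $\{Z,Y\}$ under $\Aut(\fg')$. Let $\fh$ be the connected component of $Z$ in this graph, regarded as a graph with no further structure.

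The graph $\fh$ is $K_{t,t}$-free, and its vertices are non-constant sequences. All its degrees are infinite because $(Z,Y)$ is free. So $\fh$ is a generalised pseudoplane. It is preserved by the stabiliser of $Z$ in $\Aut(\fg')$, and hence definable in $\fg'$ over $Z$. By Proposition~\ref{prop:derived} and Lemma~\ref{lem:closure}, it is finitely coded. Being connected and $\omega$-categorical, it has finite diameter.

Applying Lemma~\ref{lem:rigid} in both directions, we find a finite set over which $Z(j)$ and $Y(j)$ are interalgebraic for all $j$. Every edge of $\fh$, suitably oriented, has the same type as $(Z,Y)$, so it has such a set of the same size. For $W\in H$, let $P_W$ be the union of these sets along a shortest path from $Z$ to $W$. The sets $P_W$ have bounded size, and
\begin{equation}\label{eq:key}
W(j)\in\acl(P_W\cup\{Z(j)\})\qquad\text{for all }W\in H\text{ and }j\in\Q.
\end{equation}

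Now let elements $X_{\bar\imath}\in H$, for $\bar\imath\in\N^r$, and sets $E_{l,i}\subseteq H$ form an $r$-grid in $\fh$. We may assume that $Z\in E_{l,i}$ for all $l$ and $i$. Since $\fh$ is definable over $Z$, we then have
\[
X_{\bar\imath}\in\acl'(E_{1,i_1}\cup\dots\cup E_{r,i_r}).
\]
Let $n$ bound the size of these unions, and let $F$ and $J$ be given by Lemma~\ref{lem:acl} for $n$. Choose pairwise distinct $j_i\in J$ for $i\in\N$, and define subsets of $G^\star$ by
\[
\widehat E_{l,i}:=\bigcup_{W\in E_{l,i}}\big(P_W\cup W(F)\big)\quad\text{for }l\in[r],\qquad\widehat E_{r+1,i}:=\{Z(j_i)\}.
\]
These sets have bounded size. By Lemma~\ref{lem:acl}, the vertex $X_{\bar\imath}(j_i)$ is algebraic over the union of the sets $W(F\cup\{j_i\})$ with $W\in E_{1,i_1}\cup\dots\cup E_{r,i_r}$. Together with~\eqref{eq:key}, this gives
\[
X_{\bar\imath}(j_i)\in\acl\big(\widehat E_{1,i_1}\cup\dots\cup\widehat E_{r,i_r}\cup\widehat E_{r+1,i}\big).
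\]
The vertices $X_{\bar\imath}(j_i)$, for $(\bar\imath,i)\in\N^{r+1}$, are pairwise distinct by Remark~\ref{rem:distinct}. So $\fg$ has an $(r+1)$-grid.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
No finitely coded structure interprets a generalised pseudoplane. In particular, a finitely homogeneous structure interprets neither a pseudoplane nor a non-empty sparse graph in which all degrees are infinite.
\end{theorem}

\begin{proof}
Otherwise, Lemma~\ref{lem:closure} gives a finitely coded generalised pseudoplane. By Theorem~\ref{thm:grid}, all such graphs have finite grid dimension. One whose grid dimension is least contradicts Proposition~\ref{prop:descent}. The second statement follows from Lemma~\ref{lem:closure} and Remark~\ref{rem:generalised}.
\end{proof}

\subsection{Definable relations without large bicliques}\label{sub:graphs}

From now on, $\acl$ denotes algebraic closure including imaginaries.

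\begin{corollary}\label{cor:algebraic}
Let $\fa$ be finitely coded, and let $R\subseteq X\times Y$ be definable in $\fa^{\eq}$ over a finite set $P$. Suppose that $R$ is $K_{t,t}$-free for some $t$. Then every $(a,b)\in R$ satisfies $a\in\acl(P\cup\{b\})$ or $b\in\acl(P\cup\{a\})$. Consequently, there is a constant $\kappa$ such that
\[
|R\cap(X_0\times Y_0)|\leq\kappa\,(|X_0|+|Y_0|)\qquad\text{for all finite }X_0\subseteq X\text{ and }Y_0\subseteq Y.
\]
\end{corollary}

\begin{proof}
Suppose that $(a,b)\in R$ satisfies neither condition. View the orbit of $(a,b)$ over $P$ as a bipartite graph on the disjoint union of the orbits of $a$ and of $b$ over $P$. This is a generalised pseudoplane interpretable in $\fa$, which contradicts Theorem~\ref{thm:main}. For the second statement, let $\kappa$ bound all the numbers $|\acl(P\cup\{a\})\cap Y|$ and $|\acl(P\cup\{b\})\cap X|$, for $a\in X$ and $b\in Y$.
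\end{proof}

\section{Stable formulas}\label{sec:stable}

A formula $\varphi(\bar x;\bar y)$ is \emph{stable} if for some $n$ there are no tuples $\bar a_1,\dots,\bar a_n,\bar b_1,\dots,\bar b_n$ such that $\varphi(\bar a_i;\bar b_j)$ holds exactly when $i\leq j$. In stable theories, the absence of pseudoplanes is closely tied to one-basedness and to weak normality~\cite{Lac74,HP87}. In this section we carry this connection over to a single stable formula in a possibly unstable structure.

\begin{definition}
A \emph{meeting formula} is a formula of the form
\[
\exists z\,\big(\alpha(\bar x,z)\wedge\beta(\bar y,z)\big),
\]
where $\alpha$ and $\beta$ are formulas of $\fa^{\eq}$ without parameters such that $\alpha(\bar a,z)$ and $\beta(\bar b,z)$ have finitely many solutions for all $\bar a$ and $\bar b$.
\end{definition}

For example, adjacency in the Johnson graph, which says that two pairs have exactly one common element, is a Boolean combination of two meeting formulas.

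Fix a finitely coded structure $\fa$ and a stable formula $\varphi(\bar x;\bar y)$ without parameters; parameters can be handled by naming them, using Lemma~\ref{lem:closure}. A \emph{$\varphi$-type} is a maximal consistent set of formulas $\varphi(\bar x;\bar b)$ and $\neg\varphi(\bar x;\bar b)$ with $\bar b$ in $\fa^\star$. The $\varphi$-types form a compact Hausdorff space $S_\varphi$, on which $\Aut(\fa^\star)$ acts by homeomorphisms. We use the following results of local stability theory, which hold in every complete theory.

\begin{fact}[{see~\cite[Chapter~1, Sections~2 and~3]{Pil96}}]\label{fact:local}\leavevmode
\begin{enumerate}
\item For $p\in S_\varphi$, the set $\{\bar b:\varphi(\bar x;\bar b)\in p\}$ is defined by an instance of a formula that depends only on $\varphi$. We identify $p$ with the canonical parameter of this set, which is an imaginary in a fixed sort.
\item Every $p\in S_\varphi$ has finite Cantor--Bendixson rank $\rk(p)$.
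\item Let $X$ be a small algebraically closed set of imaginaries. For every tuple $\bar a$ of the length of $\bar x$, exactly one $\varphi$-type belongs to $X$ and is consistent with $\tp(\bar a/X)$.
\end{enumerate}
\end{fact}

For $X$ as in~(3) and $p\in S_\varphi$, let $\Omega(p/X)$ be the topological closure of the orbit of $p$ under the pointwise stabiliser of $X$.

\begin{lemma}\label{lem:unique}
Exactly one element of $\Omega(p/X)$ belongs to $X$.
\end{lemma}

\begin{proof}
By compactness, the set of elements of maximal rank in $\Omega(p/X)$ is finite and non-empty. It is invariant over $X$, so it is contained in $\acl(X)=X$. For uniqueness, choose $\bar a$ such that $p$ is consistent with $\tp(\bar a/X)$. The $\varphi$-types consistent with $\tp(\bar a/X)$ form a topologically closed set which is invariant over $X$. This set contains $\Omega(p/X)$, so Fact~\ref{fact:local}(3) applies.
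\end{proof}

We write $p\preceq q$ if $q\in\Omega(p/\acl(q))$. This relation is invariant under automorphisms and has the following two properties.
\begin{itemize}
\item[(a)] If $p\preceq q$ and $p\neq q$, then $p\notin\acl(q)$ and $\rk(p)<\rk(q)$. Indeed, $q$ is then an accumulation point of the orbit of $p$ over $\acl(q)$.
\item[(b)] If $p\preceq q$ and $p'\in\Omega(p/\acl(q))$, then $p'\preceq q$. Indeed, $\Omega(p'/\acl(q))\subseteq\Omega(p/\acl(q))$, and by Lemma~\ref{lem:unique} both sets contain exactly one element of $\acl(q)$.
\end{itemize}

\begin{proposition}\label{prop:onebased}
If $p\preceq q$, then $q\in\acl(p)$.
\end{proposition}

\begin{proof}
We first note that for any imaginary $e$, the pointwise stabiliser of $\acl(e)$ has finitely many orbits on each sort. Indeed, lying in the same orbit is an equivalence relation that is invariant over $e$, and hence definable by $\omega$-categoricity. It has boundedly many classes, and thus finitely many.

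Take a counterexample $(p,q)$ for which $\rk(q)-\rk(p)$ is least. Then $p\neq q$, so $p\notin\acl(q)$ by~(a). By Corollary~\ref{cor:algebraic}, the relation defined by $\tp(p,q)$ is not $K_{t,t}$-free for any $t$. By saturation, there are pairwise distinct $p_i$ and pairwise distinct $q_j$, for $i,j\in\N$, such that each $(p_i,q_j)$ has the type of $(p,q)$.

Let $p'\in S_\varphi$ be an accumulation point of $\{p_i:i\in\N\}$. Then $\rk(p')>\rk(p)$. The $p_i$ fall into finitely many orbits over $\acl(p')$, and $p'$ lies in the closure of one of them. So $p_i\preceq p'$ for some $i$.

Choose $j$ with $q_j\neq p'$. The same argument over $\acl(q_j)$ gives an index $i'$ with $p'\in\Omega(p_{i'}/\acl(q_j))$. Since $p_{i'}\preceq q_j$, we get $p'\preceq q_j$ by~(b), and $\rk(p')<\rk(q_j)$ by~(a).

Both $(p_i,p')$ and $(p',q_j)$ thus have a smaller difference of ranks than $(p,q)$. Hence $p'\in\acl(p_i)$ and $q_j\in\acl(p')$. It follows that $q_j\in\acl(p_i)$, a contradiction.
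\end{proof}

\begin{theorem}\label{thm:stable}
In a finitely coded structure, a formula $\varphi(\bar x;\bar y)$ without parameters is stable if and only if it is equivalent to a Boolean combination of meeting formulas.
\end{theorem}

\begin{proof}
The solution sets in a meeting formula have bounded size. By enumerating each of them, we can write the relation it defines as a finite union of relations $f(\bar x)=g(\bar y)$, where $f$ and $g$ are partial functions that need not be definable. Such relations are stable, and by Ramsey's theorem so are their Boolean combinations.

Conversely, let $\varphi$ be stable. For a pair $(\bar a,\bar b)$, let $M(\bar a,\bar b)$ be the finite set of $\varphi$-types in $\acl(\bar a)\cap\acl(\bar b)$. Let $q=q(\bar a,\bar b)$ be the unique $\varphi$-type in $\acl(\bar b)$ that is consistent with $\tp(\bar a/\acl(\bar b))$. Then $\varphi(\bar a;\bar b)$ holds if and only if $\varphi(\bar x;\bar b)\in q$.

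We claim that $q\in M(\bar a,\bar b)$. Let $p$ be the $\varphi$-type realised by $\bar a$; it belongs to $\acl(\bar a)$. Since $\acl(q)\subseteq\acl(\bar b)$, every finite part of $q$ is realised by a conjugate of $\bar a$ over $\acl(q)$. This means that $p\preceq q$. By Proposition~\ref{prop:onebased}, we have $q\in\acl(p)\subseteq\acl(\bar a)$, as claimed.

By $\omega$-categoricity, it now suffices to show that two pairs $(\bar a,\bar b)$ and $(\bar a',\bar b')$ which satisfy the same meeting formulas agree on $\varphi$. Let $\bar c$ enumerate $M(\bar a,\bar b)$ without repetitions, say with $c_1=q(\bar a,\bar b)$. Formulas isolating $\tp(\bar a,\bar c)$ and $\tp(\bar b,\bar c)$ give a meeting formula that holds of $(\bar a,\bar b)$. So there is a tuple $\bar c'$ such that
\[
\tp(\bar a',\bar c')=\tp(\bar a,\bar c)\qquad\text{and}\qquad\tp(\bar b',\bar c')=\tp(\bar b,\bar c).
\]
The entries of $\bar c'$ are distinct elements of $M(\bar a',\bar b')$. By symmetry, $M(\bar a,\bar b)$ and $M(\bar a',\bar b')$ have the same size, so $\bar c'$ enumerates $M(\bar a',\bar b')$. In particular, $q(\bar a',\bar b')$ is an entry of $\bar c'$.

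The $\varphi$-type $c_1$ is consistent with $\tp(\bar a/\acl(\bar c))$. By the first equality, $c_1'$ is consistent with $\tp(\bar a'/\acl(\bar c'))$. So is $q(\bar a',\bar b')$, because $\acl(\bar c')\subseteq\acl(\bar b')$. Fact~\ref{fact:local}(3) gives $c_1'=q(\bar a',\bar b')$. Using the second equality, we conclude that
\[
\varphi(\bar a;\bar b)\iff\varphi(\bar x;\bar b)\in c_1\iff\varphi(\bar x;\bar b')\in c_1'\iff\varphi(\bar a';\bar b').\qedhere
\]
\end{proof}

The following is a counterpart, for single formulas, of the theorem that structures in Lachlan's class are trace definable in equality~\cite[Section~5.1]{BBM25}.

\begin{corollary}\label{cor:trace}
Let $\varphi(\bar x;\bar y)$ be a stable formula in a finitely coded structure $\fa$. Then there are $d\in\N$, maps $f\colon A^{|\bar x|}\to\N^d$ and $g\colon A^{|\bar y|}\to\N^d$, and a formula $\psi$ in the language of equality such that for all $\bar a$ and $\bar b$,
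\[
\fa\models\varphi(\bar a;\bar b)\iff(\N;=)\models\psi(f(\bar a),g(\bar b)).
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:stable}, and identify the countably many imaginaries of $\fa$ with natural numbers greater than $1$. For each meeting formula that occurs, let a block of coordinates of $f(\bar a)$ list the solutions of $\alpha(\bar a,z)$, padded with $0$. Let the same block of $g(\bar b)$ list the solutions of $\beta(\bar b,z)$, padded with $1$. The meeting formula holds exactly when the two blocks have a common entry.
\end{proof}

\subsection{Lachlan's class}

Lachlan's class $\mathcal D$ is defined as the class of $\omega$-categorical $\omega$-stable structures in which every interpretable strictly minimal structure is a pure set~\cite{Lac87}. By~\cite[Theorem~5.2]{BBM25}, a structure belongs to $\mathcal D$ if and only if it is an $\omega$-stable first-order reduct of a finitely homogeneous structure, and if and only if it is stable and interpretable in $(\Q;<)$. We can weaken both hypotheses in the first description.

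\begin{corollary}\label{cor:lachlan}
A structure belongs to $\mathcal D$ if and only if it is stable and finitely coded.
\end{corollary}

\begin{proof}
Members of $\mathcal D$ are finitely coded by the above and Lemma~\ref{lem:closure}. Conversely, let $\fa$ be stable and finitely coded. It interprets no pseudoplane by Theorem~\ref{thm:main}, so it is $\omega$-stable by Lachlan's theorem~\cite{Lac74}.

Let $\fb$ be a strictly minimal structure interpretable in $\fa$, and suppose that it is not a pure set. Then algebraic closure on $\fb$ is an infinite-dimensional affine or projective geometry over a finite field~\cite[Theorem~2.1]{CHL85}. In the affine case, fix an origin. For any $r$, choose linearly independent vectors $e_{l,i}$ for $l\in[r]$ and $i\in\N$. The points given by the sums $e_{1,i_1}+\dots+e_{r,i_r}$ form an $r$-grid, where $E_{l,i}$ consists of the point given by $e_{l,i}$ and, in the affine case, the origin. This contradicts Theorem~\ref{thm:grid}.
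\end{proof}

\section{Conclusion}

The following statement collects our results for the structures that arise from finitely homogeneous ones.

\begin{theorem}
Let $\mathcal C$ be the smallest class that contains all finitely homogeneous structures and is closed under interpretations and under taking model-complete cores.
\begin{enumerate}
\item The class $\mathcal C$ contains no pseudoplane, no non-empty sparse graph with all degrees infinite, and no infinite group.
\item In every structure from $\mathcal C$, the stable formulas are, up to equivalence, the Boolean combinations of meeting formulas.
\item The stable structures in $\mathcal C$ are exactly the structures in Lachlan's class.
\end{enumerate}
\end{theorem}

\begin{proof}
All structures in $\mathcal C$ are finitely coded by Lemma~\ref{lem:closure}. Item~(1) follows from Theorem~\ref{thm:main}, Theorem~\ref{thm:grid}, and Example~\ref{ex:group}. Item~(2) is Theorem~\ref{thm:stable}. Item~(3) follows from Corollary~\ref{cor:lachlan}, since the members of $\mathcal D$ are interpretable in $(\Q;<)$.
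\end{proof}

Bodirsky, Hubi\v{c}ka, and Kone\v{c}n\'y~\cite[Question~3]{BHK26} ask whether every finitely homogeneous structure has a precompact homogeneous expansion with an amenable automorphism group. We do not answer this, but item~(1) shows that the sparse graphs of~\cite{EHN19} cannot provide a counterexample.

Theorem~\ref{thm:grid} excludes one way in which algebraic closure can grow quickly. We do not know whether it is the only one.

\begin{question}
Let $\fa$ be finitely coded. Is the number of elements of $A$ that are algebraic over a finite set $X\subseteq A$ bounded by a polynomial in $|X|$?
\end{question}

Our proof uses the code itself, and not only the resulting bound on the number of types.

\begin{question}
Is there an $\omega$-categorical pseudoplane with at most $2^{p(n)}$ types of $n$-tuples, for some polynomial $p$?
\end{question}

\end{document}
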